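# The phase transition of the parabolic Anderson model with four-dimensional white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Anderson Hamiltonian and the parabolic Anderson model on the four-dimensional torus, with white noise mollified at scale $\varepsilon$ and multiplied by $\lambda|\log\varepsilon|^{-1/2}$. We prove that there is a phase transition at $\lambda_c=2\pi/\sqrt3$, a value determined by the best constant of the Sobolev inequality. For $\lambda<\lambda_c$, the eigenvalues, the Green function and the solution converge after renormalization, and the last two have Gaussian fluctuations. For $\lambda>\lambda_c$, the solution collapses onto one point. The threshold lies strictly below the value $\sqrt2\,\pi$ at which perturbation theory becomes singular.

*MSC 2020:* 60H25, 60H17, 35J10, 82B44.

**Contents.** 1 Introduction. 2 Anderson Hamiltonian with an infrared cutoff. 3 Flow of the Green operator. 4 Sobolev inequality for the Anderson Hamiltonian. 5 The two phases. A Gaussian estimates. B Two elementary lemmas.

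## 1 Introduction

**Background.** The *Anderson Hamiltonian* is the operator $H=-\Delta-V$ with a random potential $V$. The equation $\partial_tU=-HU$ is the *parabolic Anderson model* (PAM); see König [17]. When $V$ is white noise in dimension two or three, both objects exist after renormalization. This rests on the theories of Hairer [15] and of Gubinelli, Imkeller and Perkowski [14], and the operator was constructed by Allez and Chouk [1] and Labbé [18].

In dimension four, white noise scales like the Laplacian and these theories do not apply. As for the planar stochastic heat equation (Caravenna, Sun and Zygouras [5]), one then weakens the noise logarithmically. Let $\xi$ be white noise on $\mathbb T=\mathbb R^4/\mathbb Z^4$. Let $\rho$ be a smooth even probability density supported in the unit ball, put $\rho_\varepsilon=\varepsilon^{-4}\rho(\cdot/\varepsilon)$, and set
$$
g=\frac{\lambda^2}{\log(1/\varepsilon)},\qquad V=\sqrt g\,\rho_\varepsilon*\xi,\qquad H_\varepsilon=-\Delta-V+c_\varepsilon .
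$$
Here $\lambda>0$ is fixed and $c_\varepsilon$ is a deterministic counterterm.

Gabriel and Rosati [12] analysed the perturbative expansion of the Green function. They found Gaussian fluctuations whose effective variance diverges at $\lambda=\sqrt2\,\pi$, where a transition is expected. Deng and Shen [9] proved a central limit theorem for the Green function itself when $\lambda$ is sufficiently small. To our knowledge, no non-perturbative limit theorem is known beyond small $\lambda$, and the extent of the weak disorder phase of the PAM has been open.

**Main result.** We determine this phase. The sharp Sobolev inequality of Aubin and Talenti [24] reads
$$
S\|f\|_{L^4(\mathbb R^4)}^2\le\|\nabla f\|_{L^2(\mathbb R^4)}^2,\qquad S^2=\frac{32\pi^2}{3}. \tag{1.1}
$$
We set $\lambda_c=S/\sqrt8=2\pi/\sqrt3$. All limits below are taken as $\varepsilon\to0$.

**Theorem 1.1.** (a) *Let $\lambda<\lambda_c$ and $\alpha=(1-\lambda^2/(2\pi^2))^{1/4}$. There are constants $c_\varepsilon$ with the following properties.*

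1. *For every $n$, the $n$th eigenvalue of $H_\varepsilon$ converges in probability to the $n$th eigenvalue of $-\alpha\Delta$.*

2. *For $t,m>0$ and smooth real $f,\varphi$, the norm $\|e^{-tH_\varepsilon}f\|_4$ is bounded in probability and, in probability,*
$$
\langle\varphi,e^{-tH_\varepsilon}f\rangle\to\alpha\langle\varphi,e^{t\alpha\Delta}f\rangle,\qquad
\langle\varphi,(H_\varepsilon+m)^{-1}f\rangle\to\alpha\langle\varphi,(m-\alpha\Delta)^{-1}f\rangle .
$$

3. *Centre these pairings at their medians and divide by $\sqrt g$. Any finite family of them converges jointly in law to the corresponding variables $\langle\xi,\Phi\rangle$, where respectively*
$$
\Phi=\int_0^t(e^{(t-s)\alpha\Delta}\varphi)(e^{s\alpha\Delta}f)\,ds,\qquad
\Phi=\big((m-\alpha\Delta)^{-1}\varphi\big)\big((m-\alpha\Delta)^{-1}f\big).
$$

(b) *Let $\lambda>\lambda_c$. There are a constant $C$ and random points $x_\varepsilon$ such that, for any $c_\varepsilon$, any $t>0$ and any continuous $f>0$,*
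$$
\frac{\int_{B(x_\varepsilon,\,C\varepsilon\log^2\varepsilon)}e^{-tH_\varepsilon}f}{\int_{\mathbb T}e^{-tH_\varepsilon}f}\to1\quad\text{in probability.}
$$

The two parts are proved as Theorems 5.1 and 5.2. The choice $m=\alpha$ gives the following elliptic statement.

**Corollary 1.2.** *For every $\lambda<\lambda_c$, the Green function $(H_\varepsilon+\alpha)^{-1}$ converges to $(1-\Delta)^{-1}$ in the above sense. Its rescaled fluctuations converge to*
$$
\Big(\frac{2\pi^2}{2\pi^2-\lambda^2}\Big)^{1/2}(1-\Delta)^{-1}\,\xi\,(1-\Delta)^{-1}.
$$

Our starting point is an idea from Matsuda [21]. He showed that in the plane the exact rate of the Lifshitz tail is given by the best constant of Ladyzhenskaya's inequality, and that this constant consequently marks the time at which the first moment of the PAM explodes. Related eigenvalue asymptotics are due to Chen [6], Chouk and van Zuijlen [7], and Hsu and Labbé [16]. The mechanism is a duality: the cost of a potential well is measured in $L^2$, and its effect on a wave function $f$ is measured by $\|f\|_4^2$.

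The tail exponent $(4-d)/2$ discussed in [21] vanishes for $d=4$. By (1.1), a well of any width then binds a state with probability about $e^{-S^2/(2g)}$. Since there is room for $\varepsilon^{-4}$ wells, one expects a threshold at $8\lambda^2=S^2$. Such wells appear non-rigorously in Brézin and Parisi [4] and, for $d$ near four, in Suslov [23].

This count leads to part (b). For part (a), we apply the same duality to the *random* operator, by studying the best constant in $\langle f,H f\rangle\ge\sigma\|f\|_4^2$ in the presence of an infrared cutoff. A lower bound on $\sigma$ is a convex condition on the potential, and it makes the Green operator a Lipschitz function of the noise. We show that this alone gives closed differential equations for the effective coupling and for a fourth moment. The fourth moment determines the typical Sobolev constant at each scale. Gaussian isoperimetry then improves the lower bound on $\sigma$ that was assumed, so the cutoff can be lowered. No Feynman diagrams are needed.

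Several tools are borrowed. The cutoff is that of Wetterich [25]; for flow equations in singular SPDEs, see Duch [10]. The control of fluctuations through derivatives in the noise follows Gloria and Otto [13] and Linares, Otto, Tempelmayr and Tsatsoulis [19]. A closed evolution in the logarithmic scale appears in Dunlap and Gu [11]. The splitting in Section 4 is a form of the concentration-compactness argument of Lions [20].

**Remark 1.3.** The exponent $1/4$ in $\alpha$ matches the logarithmic correction for the four-dimensional weakly self-avoiding walk (Bauerschmidt, Brydges and Slade [2]), where the interaction has the opposite sign.

We do not treat $\lambda=\lambda_c$. For $\lambda_c\le\lambda<\sqrt2\,\pi$, we also do not decide whether the Green function, at energies far above the ground state, still has Gaussian fluctuations. Part (b) excludes such an extension for the PAM.

**Structure of the paper.** Section 2 introduces the cutoff and the induction hypothesis. Section 3 computes the flow under this hypothesis, and Section 4 closes the induction. Section 5 proves Theorem 1.1. The appendices collect standard Gaussian facts and two elementary lemmas.

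**Notation.**

- $\langle f,f'\rangle=\int_{\mathbb T}ff'$ and $\operatorname{Cov}(X,Y)=\mathbb E[XY]-\mathbb EX\,\mathbb EY$ are bilinear. We put $\operatorname{Var}X=\operatorname{Cov}(X,\bar X)$.
- $e_p(x)=e^{ip\cdot x}$ for $p\in2\pi\mathbb Z^4$. Fourier multipliers are identified with their symbols.
- $\|\cdot\|_r$ is the norm of $L^r(\mathbb T)$. For a random field $Z$, we put $[Z]_r=(\mathbb E\|Z\|_r^r)^{1/r}$.
- $V^t$ is the potential built from $t\xi+\sqrt{1-t^2}\,\xi'$, where $\xi'$ is an independent white noise and $t\in[0,1]$.
- Constants $C$ depend only on $\lambda$, $\rho$ and the function $b$ below. Constants $K$ may also depend on the parameter $\delta$ below. Further dependence is shown by a subscript.

## 2 Anderson Hamiltonian with an infrared cutoff

Fix a smooth radial function $b:\mathbb R^4\to[0,1]$, nonincreasing in $|p|$, with $b=1$ for $|p|\le1/2$ and $b=0$ for $|p|\ge1$. For $q\ge1$, define
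$$
B_q(p)=q^2b(p/q),\qquad A_q=q\,\partial_qB_q,\qquad \gamma_q(p)=(|p|^2+B_q(p))^{-1}.
$$
Then $0\le A_q\le Cq^2$, $A_q(p)=0$ for $|p|\ge q$, and $\gamma_q\le4q^{-2}$. Applying (1.1) to a fixed partition $\sum\chi_i^2=1$ gives
$$
S\|f\|_4^2\le\|\nabla f\|_2^2+C\|f\|_2^2\le(1+Cq^{-2})\langle f,\gamma_q^{-1}f\rangle. \tag{2.1}
$$

**Definition 2.1.** Let $k\ge1$, and let $P_0$ be the projection onto the constants.

(i) Let $\nu_k$ be the smallest median of $\nu_k^*=\sup\operatorname{spec}(\Delta+V-B_k+k^2P_0)$.

(ii) For real $W\in L^2$, real $f\in H^1$ and $q\ge k$, set
$$
\mathcal E_q^W(f)=\|\nabla f\|_2^2+\langle f,B_qf\rangle+\int(\nu_k-W)f^2 .
$$

(iii) Let $\Omega_k(\delta)$ be the set of $W$ such that
$$
\mathcal E_q^W(f)\ge\delta\max\{\|f\|_4^2,\;q^2\|f\|_2^2\}\qquad\text{for all }q\ge k,\ f\in H^1. \tag{2.2}
$$

The set $\Omega_k(\delta)$ is closed, convex and translation invariant. By Hölder's inequality, it contains the $L^2$-neighbourhood of radius $\delta$ of $\Omega_k(2\delta)$. Potentials in $L^2$ are infinitesimally form bounded. Thus, for $W\in\Omega_k(\delta)$, the form $\mathcal E_q^W$ defines a positive self-adjoint operator. We denote its inverse by $G_q=G_q^W$.

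Testing with the constant function gives $\nu_k^*\ge\int V$. Together with the min-max principle, this yields
$$
\nu_k\ge0,\qquad |\nu_k-\nu_{k'}|\le C|k^2-k'^2|. \tag{2.3}
$$
By (A.1), we can fix $C_0\ge1$ with $\mathbb P(\|V\|_\infty>C_0\varepsilon^{-2})\le\varepsilon$. Put $q_0=\sqrt{8C_0}/\varepsilon$. If $\|V\|_\infty\le C_0\varepsilon^{-2}$, then
$$
\mathcal E_q^V(f)\ge\tfrac12\langle f,\gamma_q^{-1}f\rangle\ge\tfrac18\max\{\|f\|_4^2,\;q^2\|f\|_2^2\}\qquad(q\ge q_0). \tag{2.4}
$$

For fixed $\delta>0$ and $1\le k\le q_0$, our induction hypothesis is
$$
\mathbb P\big(V\notin\Omega_k(2\delta)\big)\le g^2. \tag{$\mathrm H_k$}
$$

**Remark 2.2.** Until the end of Section 3, we assume $(\mathrm H_k)$ and write $\Omega=\Omega_k(\delta)$. Let $\Pi$ be the nearest point projection of $L^2$ onto $\Omega$. It is $1$-Lipschitz and commutes with translations. Functions of the potential are regarded as random variables by evaluating them at $\Pi V$, or at $(\Pi V,\Pi V^t)$ if they have two arguments. All constants and all terms $o(1)$ are uniform in $k$, in $q\ge k$ and in $t$.

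Divide $\mathbb T$ into cubes $\square$ of side $1/\lceil q\rceil$, called *$q$-cells*, and put
$$
\|f\|_{r,q}=\max_\square q^{4/r}\|f\|_{L^r(\square)}.
$$
We call an operator $T$ *local* at scale $q$ if
$$
\|1_\square T1_{\square'}\|_{L^{4/3}\to L^4}\le Kq^2\big(1+q\operatorname{dist}(\square,\square')\big)^{-20}.
$$

**Lemma 2.3.** *The operators $q^2G_q^W$ with $W\in\Omega$ are local. So are the multipliers $\phi(p/q)$ with fixed $\phi\in C_c^\infty$, and products of local operators. A local operator satisfies*
$$
\|Tf\|_{4,q}\le K\|f\|_{4/3,q},\qquad \|Tf\|_4\le K\|f\|_4,\qquad
\|Tf\|_4^4\le K\|f\|_{4/3,q}^{8/3}\|f\|_{4/3}^{4/3}, \tag{2.5}
$$
$$
\|e_{-p}Te_p-T1\|_4\le K|p|/q. \tag{2.6}
$$

*Proof.* We use the method of Combes and Thomas [8]. Let $\psi(x)=20\log(1+\theta q|x-x_0|)$ with $0<\theta\le1$. The convolution kernel $\check B_q$ is bounded by $C_nq^6(1+q|x|)^{-n}$ for every $n$. Hence the bilinear form satisfies
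$$
\begin{aligned}
\mathcal E_q^W(e^\psi f,e^{-\psi}f)
&=\mathcal E_q^W(f)-\int|\nabla\psi|^2f^2+\iint\check B_q(x-y)\big[\cosh(\psi(x)-\psi(y))-1\big]f(x)f(y)\\
&\ge\mathcal E_q^W(f)-C\theta^2q^2\|f\|_2^2 .
\end{aligned}
$$
If $C\theta^2\le\delta/2$, this is at least $\frac\delta2\|f\|_4^2$. Taking $f=e^\psi G_qF$ gives
$$
\|e^\psi G_qF\|_4\le2\delta^{-1}\|e^\psi F\|_{4/3}.
$$
With $x_0\in\square'$, this proves the first claim. The second follows from the decay of the kernel. The third follows from $\|f\|_{L^{4/3}(\square)}\le q^{-2}\|f\|_{L^4(\square)}$.

Summing over cells gives the first bound in (2.5). Young's inequality gives $\|Tf\|_4^4\le Kq^8\sum_\square\|f\|_{L^{4/3}(\square)}^4$, which implies the other two.

For (2.6), let $x_0$ be the centre of $\square$ and put $e=e_p(\cdot-x_0)$. Then
$$
e_{-p}Te_p-T1=(\bar e-1)Te+T(e-1).
$$
Since $|e(x)-1|\le|p||x-x_0|$, both terms have $L^4(\square)$-norm at most $K|p|/q^2$. ∎

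We call a map $Z:\Omega\times\Omega\to L^r$ *$r$-regular* at scale $q$ if it is bounded by $K$ and is $K$-Lipschitz from $L^2\times L^2$, both for the norm $\|\cdot\|_{r,q}$. Regularity at scales $q$ and $Nq$ is equivalent, up to constants depending on $N$.

**Lemma 2.4.**

(i) *Translates of regular fields are regular. Products are regular, with the exponents of Hölder's inequality.*

(ii) *If $Z$ is $4/3$-regular, then $q^2G_qZ$ is $4$-regular.*

(iii) *If $Z$ is $1$-regular and $\phi\in C_c^\infty$, then $Z'=\phi(p/q)Z$ satisfies $[Z'-\mathbb EZ']_4\le K_\phi\sqrt g$.*

(iv) *If $Z$ is $1$-regular and $|\chi|\le1$ is supported in a ball of radius $M/q$, then $\operatorname{Var}(q^4\int\chi Z)\le K_Mg$.*

*Proof.* Part (i) is immediate. For (ii), combine (2.5) with
$$
G_q^{W+h}-G_q^W=G_q^{W+h}\,h\,G_q^W,\qquad \|h\|_{2,q}\le q^2\|h\|_2 .
$$
In (iii) and (iv), the variables $Z'(x)$ and $q^4\int\chi Z$ have bounded Lipschitz constants, so Lemma A.1(i) applies. ∎

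## 3 Flow of the Green operator

By stationarity, $\mathbb EG_q$ is a multiplier $\bar G_q(p)>0$. We define
$$
\tilde G_q=G_q-\bar G_q,\qquad \Sigma_q(p)=\frac1{\gamma_q(p)}-\frac1{\bar G_q(p)},\qquad
w_q(p)=\frac{e_{-p}\,G_qe_p}{\bar G_q(p)},\qquad u_q=w_q(0).
$$
The fields $w_q(p)$ are stationary with mean one. A dot denotes $-q\,\partial_q$, and we often omit the index $q$.

We have $\dot G=GAG$. Hence $\dot{\bar G}=A\bar G^2+D$, where
$$
D(p)=\mathbb E\langle e_{-p},\tilde GA\tilde Ge_p\rangle=\sum_{p'}A(p')\operatorname{Var}\langle e_{-p'},Ge_p\rangle .
$$
It follows that
$$
\dot\Sigma(p)=\frac{D(p)}{\bar G(p)^2},\qquad
\dot w(p)=\frac{e_{-p}\,GA\tilde Ge_p-D(p)\,w(p)}{\bar G(p)}. \tag{3.1}
$$
Let $P=b(p/(2q))$, so that $A=PAP$. Lemma 2.4 gives $[P\tilde Ge_p]_4\le K\sqrt g\,q^{-2}$ for every $p$. Since $GA$ is local,
$$
0\le D(p)\le Kgq^{-2},\qquad [\dot w(p)]_4\le K\sqrt g\,\big(1+(q^2\bar G(p))^{-2}\big). \tag{3.2}
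$$

**Lemma 3.1.** *The restrictions of $\bar G_q$ and $D_q$ to $|p|\le q$ extend to even functions on $\mathbb R^4$ such that*
$$
|\nabla^j\bar G_q|\le Kq^{-2-j},\qquad |\nabla^jD_q|\le Kgq^{-2-j}\qquad(0\le j\le4).
$$

*Proof.* Let $P_x$ be the kernel of $P$ centred at $x$. By locality,
$$
\|GP_x\|_{L^4(\square)}\le Kq\,(1+q\operatorname{dist}(x,\square))^{-20}.
$$
The kernel $\langle P_x,GP_y\rangle$ of $PGP$ has gradient $(GP_x)(GP_y)$ with respect to the potential. Both the kernel and the $L^2$-norm of its gradient are therefore at most $Kq^2(1+q|x-y|)^{-20}$.

By Lemma A.1(i), the kernel of $P\tilde GP$ obeys this bound in $L^2(\mathbb P)$ with an extra factor $\sqrt g$. Hence the kernel of $\mathbb E[P\tilde GP\,A\,P\tilde GP]$ obeys it with an extra factor $g$. Integrating the two averaged kernels against $\cos(p\cdot x)$ over $[-\frac12,\frac12]^4$ gives the extensions. ∎

**Proposition 3.2.** *The field $u_q$ is $4$-regular. For fixed $N$, uniformly in $q\le q'\le Nq$ and $|p|\le Nq$,*
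$$
[G_{q'}e_p-\gamma_{q'}(p)\,u_qe_p]_4=o(q^{-2}),\qquad [u_{q'}-u_q]_4=o(1). \tag{3.3}
$$

*Proof. Step 1: zero momentum.* Put $X=k^2\langle1,G_k1\rangle$. On $\{V\in\Omega\}$, the operator $G_k^{-1}-k^2P_0$ is nonnegative exactly when $X\le1$, and strictly positive exactly when $X<1$. By the definition of $\nu_k$, each of the events $\{X\le1\}$ and $\{X\ge1\}$ has probability at least $\frac12-g^2$. Since $X$ is $K$-Lipschitz, $|\mathbb EX-1|\le K\sqrt g$. Thus $|\Sigma_k(0)|\le K\sqrt g\,k^2$.

By (3.1) and (3.2), we have $|\dot\Sigma_q(0)|\le Kgq^2$ as long as $|\Sigma_q(0)|\le q^2$. Integrating upwards from $k$ gives
$$
|\Sigma_q(0)|\le K\sqrt g\,q^2\qquad(q\ge k). \tag{3.4}
$$
In particular, $u_q$ is $4$-regular and $[\dot u_q]_4\le K\sqrt g$. This proves the second estimate in (3.3). By Lemma 3.1, there is $c\in(0,1)$, depending only on $K$, such that the extension of $\bar G_q$ is at least $\frac12q^{-2}$ on $|p|\le cq$.

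*Step 2: the scales $q\ge q_0$.* On $\{V\in\Omega\}$,
$$
(\gamma_q(p)^{-1}+\nu_k)\,G_qe_p=e_p+G_q(Ve_p).
$$
We have $[V]_4\le C\sqrt g\,\varepsilon^{-2}$, and the complementary event has probability at most $g^2$. By (2.5),
$$
[G_qe_p-(\gamma_q(p)^{-1}+\nu_k)^{-1}e_p]_4\le K\sqrt g\,q^{-2}.
$$
Comparison with (3.4) at $p=0$, $q=q_0$ yields $\nu_k\le K\sqrt g\,q_0^2$. Therefore
$$
|\Sigma_q(p)|\le K\sqrt g\,q^2,\qquad [w_q(p)-1]_4\le K\sqrt g\qquad(q\ge q_0,\ |p|\le cq). \tag{3.5}
$$

*Step 3: dependence of $w$ on $p$.* Let $q\le q_0$ and $|p|\le cq$. We can also write
$$
\dot w(p)=\frac{e_{-p}GAGe_p}{\bar G(p)}-\frac{\mathbb E\langle e_{-p},GAGe_p\rangle}{\bar G(p)^2}\,e_{-p}Ge_p .
$$
Apply (2.6) to the local operators $q^2G$ and $q^2GAG$. Together with (3.2), this gives
$$
[\dot w_q(p)-\dot u_q]_4\le K\min\{\sqrt g,\ |p|/q\}.
$$
We integrate against $dq/q$ from $q_0$ downwards and use (3.5):
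$$
[w_q(p)-u_q]_4\le K\sqrt g\log(1/g)\le Kg^{1/3}. \tag{3.6}
$$

*Step 4: dependence of $\Sigma$ on $p$.* In the same range, put $X_{p',p}=\langle e_{-p'},Ge_p\rangle/\bar G(p)$. Then $\dot\Sigma(p)=\sum_{p'}A(p')\operatorname{Var}X_{p',p}$. The gradient
$$
\nabla X_{p',p}=e_p\,w(p)\,Ge_{-p'}
$$
has $L^2$-norm at most $Kq^{-2}$. By (3.6), it differs from $e_p\nabla X_{p',0}$ by at most $Kg^{1/3}q^{-2}$ in the norm $[\cdot]_2$. Moreover,
$$
\|\rho_\varepsilon*(e_pZ)-e_p\,(\rho_\varepsilon*Z)\|_2\le\varepsilon|p|\,\|Z\|_2. \tag{3.7}
$$
In the covariance formula (A.3), the factors $e_p$ and $\bar e_p$ cancel. Since $\sum_{p'}A(p')\le Cq^6$, we obtain
$$
|\dot\Sigma_q(p)-\dot\Sigma_q(0)|\le Kgq^2(g^{1/3}+\varepsilon q).
$$

By Lemma 3.1, we may apply Lemma B.1 to $\dot\Sigma_q/(gq^2)$. By (3.5), we may also apply it to $\Sigma_{q_0}/q_0^2$. Integration in $q$ gives
$$
|\Sigma_q(p)-\Sigma_q(0)|\le K|p|^2\Big(g^{1/4}+g\int_q^{q_0}(g^{1/3}+\varepsilon q')^{1/2}\frac{dq'}{q'}\Big)\le Kg^{1/6}|p|^2, \tag{3.8}
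$$
because $g\log q_0\le C$.

*Step 5: conclusion.* We have shown that $\Sigma_q(p)=o(q^2)$ and $[w_q(p)-u_q]_4=o(1)$ whenever $q\ge k$ and $|p|\le cq$.

If $cq<|p|\le Nq$, start at scale $|p|/c$ and integrate (3.1) down to $q$. The logarithmic length of this interval is bounded. By (3.2), $\Sigma(p)$ changes by at most $K_Ngq^2$. Hence $\bar G(p)$ stays above $q^{-2}/K_N$, and $w(p)$ and $u$ change by at most $K_N\sqrt g$ in $[\cdot]_4$. Both estimates thus hold for $|p|\le Nq$, and (3.3) follows. ∎

We next apply $G_q$ to rough fields. We use the identities
$$
G_q-G_{Nq}=G_{Nq}(B_{Nq}-B_q)G_q,\qquad
\gamma_q-\gamma_{Nq}=\gamma_{Nq}(B_{Nq}-B_q)\gamma_q. \tag{3.9}
$$
Let $u_q^t$ be the field $u_q$ built from $V^t$, and put $v_q=u_q^t(\cdot+y)$ with $|y|\le2\varepsilon$. For integers $n\ge1$ and $n'\ge0$ with $n+n'\le4$, set
$$
F_q=u_q^{\,n-1}v_q^{\,n'},\qquad \mu=\mathbb E\int u_q^{\,n}v_q^{\,n'}.
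$$
The field $F_q$ is stationary and $4/3$-regular, and $|\mu|\le K$.

**Lemma 3.3.** *If $|p|/q$ stays bounded, then $[G_q(F_qe_p)-\mu\,\gamma_q(p)\,u_qe_p]_4=o(q^{-2})$.*

*Proof.* Fix $N$. By (3.3) and Hölder's inequality, $[F_q-F_{Nq}]_{4/3}=o(1)$. At scale $Nq$, apply the first bound of (2.5) to $F_{Nq}e_p$ and the third to $(F_q-F_{Nq})e_p$. This gives
$$
[G_{Nq}(F_qe_p)]_4\le K(Nq)^{-2}+o(q^{-2}),
$$
with $K$ independent of $N$.

Put $Z=(B_{Nq}-B_q)G_q(F_qe_p)$. Lemma 2.4 gives $[Z-\mathbb EZ]_4\le K_N\sqrt g$. By stationarity, the symmetry of $G_q$ and (3.3),
$$
\mathbb EZ=(B_{Nq}-B_q)(p)\,\mathbb E\langle G_qe_{-p},F_qe_p\rangle\,e_p
=\big((B_{Nq}-B_q)(p)\,\gamma_q(p)\,\mu+o(1)\big)e_p .
$$
By (3.3) and (3.9), the field $G_{Nq}Z$ therefore equals $\mu(\gamma_q-\gamma_{Nq})(p)u_qe_p$, up to $o(q^{-2})$ in $[\cdot]_4$. Let $\varepsilon\to0$ and then $N\to\infty$. ∎

The effective coupling is $gJ_q(1)$, where
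$$
m_q(t)=\mathbb E\big\langle\rho_\varepsilon*u_q^2,\ \rho_\varepsilon*(u_q^t)^2\big\rangle,\qquad J_q(t)=\int_0^tm_q(s)\,ds .
$$
We measure scales by $\tau_q=\frac g{2\pi^2}\log(q_0/q)$.

**Proposition 3.4.** *Let $\lambda^2<2\pi^2$. Uniformly in $k\le q\le q_0$,*
$$
J_q(1)=\frac1{1-\tau_q}+o(1),\qquad [u_q]_2^2=(1-\tau_q)^{-1/4}+o(1),\qquad [u_q]_4^4=(1-\tau_q)^{-3/2}+o(1).
$$

*Proof.* Write $\mathcal R$ for any quantity bounded by $o(1)+K(\varepsilon q+q^{-1})$. Then $g\int_k^{q_0}|\mathcal R|\,dq/q=o(1)$.

Put $I_{n,n'}=\mathbb E\langle u^{n-1}v^{n'},GA(u-1)\rangle$. By (3.1),
$$
\dot u=GA(u-1)-I_{1,0}\,u. \tag{3.10}
$$
Expanding $A(u-1)$ in a Fourier series gives
$$
I_{n,n'}=\sum_pA(p)\operatorname{Cov}(X_p,Y_p),\qquad X_p=\langle u^{n-1}v^{n'},Ge_p\rangle,\qquad Y_p=\langle e_{-p},u\rangle .
$$

The derivative of $u$ in the direction $h$ is $G(hu)$. Let $G'$ be the Green operator belonging to $v$. Then
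$$
\begin{aligned}
\nabla Y_p&=u\,Ge_{-p}&&\simeq\gamma(p)\,u^2e_{-p},\\
\nabla_1X_p&=G(u^{n-1}v^{n'})\,Ge_p+(n-1)\,u\,G(u^{n-2}v^{n'}Ge_p)&&\simeq\mu\big(\gamma(0)\gamma(p)+(n-1)\gamma(p)^2\big)u^2e_p,\\
(\nabla_2X_p)(\cdot+y)&=n'\,v\,G'(u^{n-1}v^{n'-1}Ge_p)&&\simeq n'\mu\,\gamma(p)^2\,v^2e_p .
\end{aligned}
$$
Terms with a zero coefficient are omitted. The gradients are bounded in $L^2$ by $Kq^{-2}$ in the first line and by $Kq^{-4}$ in the others. The sign $\simeq$ allows errors $o(q^{-2})$ and $o(q^{-4})$, respectively, in $[\cdot]_2$.

To obtain these approximations, first replace $Ge_{\pm p}$ by $\gamma(p)ue_{\pm p}$. Inside another Green operator, this is justified by the last bound in (2.5). Then apply Lemma 3.3, which also holds with the two potentials exchanged.

We insert the gradients into (A.3). We use (3.7), the estimate $|e^{ip\cdot y}-1|\le2\varepsilon q$ and the identity $t\int_0^1m(st)\,ds=J(t)$. The result is
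$$
I_{n,n'}=g\mu\Big(J(1)\,\gamma(0)\sum_pA\gamma^2+\big[(n-1)J(1)+n'J(t)\big]\sum_pA\gamma^3\Big)+g\mathcal R .
$$
The first term equals $\mu I_{1,0}+g\mathcal R$, so it is cancelled by the last term of (3.10).

For the second sum, write $\gamma_q(p)^2=|p|^{-4}\omega(|p|/q)$, where $\omega(0)=0$ and $\omega(1)=1$. The function $2A\gamma^3$ is the dot derivative of $\gamma^2$. A Riemann sum approximation thus gives
$$
\sum_pA\gamma^3=\frac{2\pi^2}{2(2\pi)^4}\int_0^1\omega'(r)\,dr+O(q^{-1})=\frac1{16\pi^2}+O(q^{-1}).
$$
The terms containing $\dot v$ are treated symmetrically. We obtain
$$
\frac{d\mu}{d\tau}=\frac\mu8\Big(\big[n(n-1)+n'(n'-1)\big]J(1)+2nn'J(t)\Big)+\mathcal R, \tag{3.11}
$$
and $\mu=1+o(1)$ at $\tau=0$ by (3.5).

Take $n=n'=2$ and average over $y$ with density $\rho_\varepsilon*\rho_\varepsilon$. This gives
$$
\partial_\tau m(t)=m(t)\big(\tfrac12J(1)+J(t)\big)+\mathcal R .
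$$
Since $m=\partial_tJ$, integration over $t\in[0,1]$ closes the equation:
$$
\partial_\tau J(1)=J(1)^2+\mathcal R .
$$
We know that $J(1)\le K$ and $\tau\le\lambda^2/(2\pi^2)+o(1)$. Gronwall's lemma gives the first claim. The other two follow from (3.11) with $(n,n')=(2,0)$ and $(4,0)$. ∎

## 4 Sobolev inequality for the Anderson Hamiltonian

Throughout this section, $\lambda<\lambda_c$. We show that the cutoff can be lowered to a bounded scale.

**Theorem 4.1.** *There are $\delta>0$ and $k_*<\infty$ such that, for all small $\varepsilon$, the hypothesis $(\mathrm H_k)$ holds for some $k\in[k_*,2k_*]$.*

The typical Sobolev constant at scale $q$ will be bounded below in terms of
$$
S_q=S(1-\tau_q)^{3/4}.
$$
For $1\le q\le q_0$, we have $\tau_q<2/3$ and hence $4\le S_q\le S$. Convexity and the identity $\frac32S^2=16\pi^2$ give
$$
S_q^2\ge S^2-16\pi^2\tau_q=(S^2-8\lambda^2)+8g\log q+o(1).
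$$
Since $S^2>8\lambda^2$, we can fix $a\in(0,\frac18)$, depending only on $\lambda$, such that for small $\varepsilon$
$$
d_q:=(1-4a)S_q\quad\text{satisfies}\quad d_q^2\ge8g\log q+2a. \tag{4.1}
$$

We set $\delta=a/100$. The remaining constants are chosen in this order: $L$ large, $\theta$ small, $M\ge L^2+1$ large, $N$ large, and $k_*\ge4M$ large. Finally, $\varepsilon$ is small. In the next three statements, we assume $(\mathrm H_k)$ with $k\ge k_*$, and we put $\Omega=\Omega_k(\delta)$.

**Definition 4.2.** Let $k\le q\le q_0$, let $x$ be the centre of a $q$-cell, and put $Q=B(x,M/q)$. We denote by $\mathcal T_{q,x}$ the set of $W\in\Omega$ such that
$$
\|1_Q(G_q^W-G_{Nq}^W)1_Q\|_{L^{4/3}\to L^4}\le\frac{1+a}{S_q},\qquad
\|1_QG_q^W1_Q\|_{L^2\to L^2}\le\frac{10}{q^2}. \tag{4.2}
$$

**Lemma 4.3.** *We have $\mathbb P\big(\operatorname{dist}_{L^2}(V,\mathcal T_{q,x})\ge d_q\big)\le q^{-4}e^{-a/g}$.*

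*Proof.* By (4.1) and Lemma A.1(ii), it suffices to show that $\mathbb P(V\in\mathcal T_{q,x})\to1$ uniformly.

Put $\gamma'=\gamma_q-\gamma_{Nq}\ge0$. By (3.9), the kernel of $G_q-G_{Nq}$ is
$$
\sum_{|p|\le Nq}(B_{Nq}-B_q)(p)\;G_{Nq}e_p\otimes G_qe_{-p}. \tag{4.3}
$$
We replace both factors according to (3.3). The sum of the coefficients is $O(q^6)$. By stationarity, the expected error in each rank-one term, as an operator from $L^{4/3}(Q)$ to $L^4(Q)$, is $o(q^{-4})|Q|^{1/2}=o(q^{-6})$. Therefore
$$
\mathbb E\,\big\|1_Q(G_q-G_{Nq}-u\gamma'u)1_Q\big\|_{L^{4/3}\to L^4}=o(1),
$$
where $u=u_q$ acts by multiplication. The corresponding error on $L^2(Q)$ is $o(q^{-2})$.

The two norms of $1_Qu\gamma'u1_Q$ are the suprema of $\|uf\|_{L^4(Q)}^2$ and $\|uf\|_{L^2(Q)}^2$ over $f=(\gamma')^{1/2}\phi$ with $\|\phi\|_2=1$. Such $f$ satisfy
$$
\langle f,\gamma_q^{-1}f\rangle\le1,\qquad |f|\le C_Nq,\qquad |\nabla f|\le C_Nq^2 .
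$$
After rescaling $Q$ to a fixed ball, the functions $f/q$ thus lie in a fixed compact set of continuous functions. Apply Lemma 2.4(iv) to $u^4$ and $u^2$ on a finite net of this set. Uniformly in $f$, and in probability, we get
$$
\int_Qu^4f^4\le[u]_4^4\,\|f\|_4^4+o(1),\qquad \int_Qu^2f^2\le[u]_2^2\,\|f\|_2^2+o(q^{-2}).
$$

By Proposition 3.4 and (2.1), the first supremum is at most $(1+Ck_*^{-2})/S_q+o(1)$. The second is at most $(8+o(1))q^{-2}$. Finally, $\|G_{Nq}\|_{L^2\to L^2}\le(\delta N^2q^2)^{-1}\le q^{-2}$. This proves (4.2). ∎

A *partition* is a finite family of Lipschitz functions $\chi_i\ge0$ with $\sum\chi_i^2=1$. Its *error* on $f$, for a form $\mathcal E$, is $|\sum_i\mathcal E(\chi_if)-\mathcal E(f)|$.

**Lemma 4.4.** *Suppose that $\operatorname{dist}_{L^2}(V,\mathcal T_{q,x})<d_q$ and $\|\varphi\|_4\le1$. There is a partition $\chi_0,\chi_1,\dots$ with the following properties.*

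(i) *For $i\ge1$, the function $\chi_i$ is supported in a ball of radius $N^{-1/2}/q$.*

(ii) *For each of the forms $\mathcal E^V_{q'}$, the error on $f$ is at most $\frac\delta{20}\|f\|_4^2$.*

(iii) *If $f$ is supported in $Q$, then*
$$
\mathcal E_q^V(\chi_0f)\ge a\int\varphi^2\chi_0^2f^2+\frac a{10}q^2\|\chi_0f\|_2^2 .
$$

*Proof.* Choose $W\in\mathcal T_{q,x}$ with $\|V-W\|_2<d_q$, and put $h=(|V-W|+a\varphi^2)1_Q$. Then $\|h\|_2\le(1-3a)S_q$.

Call an $Nq$-cell *heavy* if $\|h\|_{L^2(\square)}>\eta$, and let $h'$ be $h$ set to zero on the heavy cells. Locality and Schur's test give
$$
\|\sqrt{h'}\,G^W_{Nq}\sqrt{h'}\|_{L^2\to L^2}\le K\eta,
$$
with $K$ independent of $N$. We fix $\eta=a/K$. By (4.2) and Hölder's inequality,
$$
\|\sqrt{h'}\,G^W_q\sqrt{h'}\|_{L^2\to L^2}\le(1-3a)(1+a)+a\le1-a .
$$
Equivalently, $\int h'f^2\le(1-a)\mathcal E_q^W(f)$ for all $f$. In the same way, the second bound in (4.2) gives $q^2\int_Qf^2\le10\,\mathcal E_q^W(f)$. Hence (iii) holds whenever $\chi_0$ vanishes on the heavy cells.

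There are at most $S^2/\eta^2$ heavy cells. We cut them out one after another with Lemma B.2(ii), using the radii $1/(Nq)$ and $N^{-1/2}/q$. The total error is at most $C\eta^{-2}(\log N)^{-3/2}\|f\|_4^2$, which gives (ii) for large $N$. ∎

Let $\mathbb G=\{q_0e^{jg}:j\in\mathbb Z\}$. This grid has at most $Cg^{-2}$ points in $[1,q_0]$. By (2.3), changing $q$ or $k$ by a factor of at most $e^g$ changes $\mathcal E_q^W(f)$ by at most $Cgq^2\|f\|_2^2$. Under (2.2), this is a relative change $O(g)$.

**Proposition 4.5.** *If $k\in\mathbb G$, then $\mathbb P\big(V\in\Omega_k(\delta)\setminus\Omega_k(3\delta)\big)\le g^5$.*

*Proof.* By Lemma 4.3, the following holds outside an event of probability at most $\varepsilon+Cg^{-2}e^{-a/g}\le g^5$. The bound (2.4) is valid, and Lemma 4.4 applies to every $q\in\mathbb G\cap[k,q_0]$ and every centre of a $q$-cell.

Assume this, and assume $V\in\Omega_k(\delta)$. Fix $q\in\mathbb G\cap[k,q_0]$ and write $\mathcal E=\mathcal E_q^V$. By (2.4) and the observation preceding the proposition, it suffices to prove (2.2) for $\mathcal E$ with the constant $4\delta$.

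*The $L^2$ bound.* Let $f$ be supported in one of the balls $Q$, and apply Lemma 4.4 with $\varphi=0$. For $i\ge1$, Hölder's inequality gives
$$
\mathcal E(\chi_if)\ge\delta\|\chi_if\|_4^2\ge C^{-1}\delta Nq^2\|\chi_if\|_2^2\ge\tfrac a{10}q^2\|\chi_if\|_2^2 .
$$
The error of the partition is at most $\mathcal E(f)$. Thus $2\mathcal E(f)\ge\frac a{10}q^2\|f\|_2^2$.

For general $f$, Lemma B.2(i) with radius $M/(2q)$ now gives
$$
\mathcal E(f)\ge\big(\tfrac a{20}-CM^{-2}\big)q^2\|f\|_2^2\ge4\delta q^2\|f\|_2^2 .
$$

*The $L^4$ bound.* Let $\sigma=\inf\{\mathcal E(f):\|f\|_4=1\}$, so that $\sigma\ge\delta$. Suppose that $\sigma<4\delta$. Choose $f$ with $\|f\|_4=1$ and $\mathcal E(f)\le1.1\,\sigma$. Choose $r$ and $y$ such that
$$
\int_{B(y,r)}f^4=\max_{y'}\int_{B(y',r)}f^4=\frac12 .
$$
Call $\chi$ *light* if $\int_{\{\chi\ne0\}}f^4\le\frac12$. For light $\chi$, the Cauchy–Schwarz inequality gives
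$$
\mathcal E(\chi f)\ge\sigma\|\chi f\|_4^2\ge\sqrt2\,\sigma\int\chi^2f^4. \tag{4.4}
$$
We shall construct a partition with error at most $0.1\,\sigma$ whose members are light, with at most one exception. The exceptional member will satisfy
$$
\mathcal E(\chi f)\ge\sqrt2\,\sigma\int\chi^2f^4-0.1\,\sigma. \tag{4.5}
$$
Summing over the partition then gives $1.3\,\sigma\ge\sqrt2\,\sigma$, a contradiction.

If $r\ge L/q$, use Lemma B.2(i) with radius $L/q$. All members are light. The error is at most $CL^{-2}\delta^{-1}\mathcal E(f)\le0.1\,\sigma$.

Suppose that $r<L/q$. Lemma B.2(ii), with centre $y$ and radii $r$ and $Lr$, gives a partition $\chi_{\rm in},\chi_{\rm out}$ with error at most $\delta/20$. The function $\chi_{\rm out}$ is light. Let $q'$ be the largest point of $\mathbb G$ not exceeding $\max\{q,\theta/r\}$. Then
$$
q'\ge q,\qquad \theta/2\le q'r\le L,
$$
and either $q'=q$ or $q'r\le\theta$. Since $0\le B_{q'}-B_q\le q'^2$, every $f'$ supported in $B(y,Lr)$ satisfies
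$$
\mathcal E(f')\ge\mathcal E_{q'}^V(f')-C(L\theta)^2\|f'\|_4^2\ge\mathcal E_{q'}^V(f')-0.1\,\delta\|f'\|_4^2. \tag{4.6}
$$

If $q'>q_0$, then (2.4) and (4.6) give (4.5) for $\chi_{\rm in}$, and the construction is complete.

If $q'\le q_0$, then $B(y,Lr)\subset B(x,M/q')$ for the centre $x$ of some $q'$-cell. Apply Lemma 4.4 at $(q',x)$ with $\varphi=f$, and split $\chi_{\rm in}$ into the functions $\chi_i\chi_{\rm in}$. The total error is at most $\delta/10$. The members with $i\ge1$ are light, provided that $N^{-1/2}\le\theta/2$. The member $\chi_0\chi_{\rm in}$ satisfies (4.5) by Lemma 4.4(iii) and (4.6), because $a\ge\sqrt2\,\sigma$. ∎

*Proof of Theorem 4.1.* Put $k_j=q_0e^{-jg}$. We claim that, as long as $k_j\ge k_*$,
$$
\mathbb P\big(V\notin\Omega_{k_j}(3\delta)\big)\le(j+1)g^5 .
$$
For $j=0$, this follows from (2.4). Suppose it holds for $j$. The observation preceding Proposition 4.5 gives $\Omega_{k_j}(3\delta)\subset\Omega_{k_{j+1}}(2\delta)$. Since $(j+1)g^5\le Cg^3\le g^2$, the hypothesis $(\mathrm H_{k_{j+1}})$ holds. Proposition 4.5 then proves the claim for $j+1$. We take for $k$ the last $k_j\ge k_*$. ∎

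## 5 The two phases

**Theorem 5.1.** *Let $\lambda<\lambda_c$, and let $k$ be as in Theorem 4.1. Then Theorem 1.1(a) holds with $c_\varepsilon=\nu_k$.*

*Proof.* Write $G=G_k$, $B=B_k$, $\gamma=\gamma_k$, $u=u_k$ and $H=-\Delta+\nu_k-W$. Constants may now depend on $k_*$ and on the test functions. Recall that $\Pi V=V$ with probability tending to one.

Since $\tau_k\to\lambda^2/(2\pi^2)$, Proposition 3.4 and Lemma 2.4(iv) give, for bounded $\chi$,
$$
J_k(1)\to\alpha^{-4},\qquad \int\chi u\to\int\chi,\qquad \int\chi u^2\to\alpha^{-1}\int\chi\quad\text{in probability.} \tag{5.1}
$$

*The resolvent.* Let $R(z)=(H-z)^{-1}$. On $\Omega$, we have $H+k^2\ge G^{-1}$. Factoring $R(z)$ through $(H+k^2)^{-1/2}$ on both sides gives
$$
\|R(z)\|_{L^{4/3}\to L^4}\le\delta^{-1}\sup_{E\in\operatorname{spec}H}\frac{E+k^2}{|E-z|}. \tag{5.2}
$$
Fix $z\notin[-4k_*^2,\infty)$ and fix $p$. Let $\approx$ denote equality up to a term that tends to zero in $L^4$ in probability. By (3.3), Lemma 3.3 and (5.1),
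$$
Ge_p\approx\gamma(p)\,ue_p,\qquad G(ue_p)\approx\alpha^{-1}\gamma(p)\,ue_p,\qquad B(ue_p)\approx B(p)e_p .
$$
We insert these relations into
$$
R(z)=\big(1+R(z)(B+z)\big)G. \tag{5.3}
$$
First we get $R(z)(ue_p)\approx\alpha^{-1}R(z)e_p$. Then we get
$$
R(z)e_p\approx\gamma(p)\big(ue_p+(B(p)+z/\alpha)R(z)e_p\big).
$$
Consequently,
$$
R(z)e_p\approx\frac{\alpha\,ue_p}{\alpha|p|^2-z},\qquad R(z)(ue_p)\approx\frac{ue_p}{\alpha|p|^2-z}. \tag{5.4}
$$

*Eigenvalues.* Take $z=-5k_*^2$ and any fixed $N'$. By (5.1) and (5.4), the functions $\sqrt\alpha\,ue_p$ with $|p|\le N'k$ are asymptotically orthonormal approximate eigenvectors of $R(z)$. By (4.3), (3.3) and (2.2), the restriction of $G$ to their orthogonal complement has norm at most $K(N')^{-2}+o(1)$ in probability. By (5.3), the same holds for $R(z)$. Since $N'$ is arbitrary, the min-max principle proves assertion 1.

*Convergence.* For $m>0$, let $\Omega'$ be the closed convex set of $W\in\Omega$ with $H\ge-m/2$. By assertion 1, $V$ lies in the interior of $\Omega'$ with probability tending to one. On $\Omega'$, the bound (5.2) is uniform at $z=-m$, so (5.4) holds there as well.

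For the semigroup, apply Cauchy's formula on the boundary of a fixed acute sector around $[-5k_*^2,\infty)$. The bound (5.2) is uniform on this contour. Dominated convergence and approximation by trigonometric polynomials give
$$
(H+m)^{-1}f\approx\alpha u\,(m-\alpha\Delta)^{-1}f,\qquad e^{-tH}f\approx\alpha u\,e^{t\alpha\Delta}f .
$$
Together with (5.1), this proves assertion 2.

*Fluctuations.* Let $X$ be a real linear combination of the pairings, and let $\Phi$ be the same combination of the functions in assertion 3. Define $\Omega'$ with the smallest $m$ that occurs.

The gradient of $\langle\varphi,R(z)f\rangle$ is $(R(z)\varphi)(R(z)f)$. By (5.2) and Cauchy's formula, $X$ is therefore $K$-Lipschitz on $\Omega'$. By (5.4),
$$
\|\nabla X-\alpha^2u^2\Phi\|_2\to0\quad\text{in probability.}
$$

Extend $X$ to $L^2$ by projecting onto $\Omega'$, and put $\hat X=(X-\mathbb EX)/\sqrt g$. This variable is bounded in $L^4(\mathbb P)$. For $\Psi\in C_b^1(\mathbb R)$, formula (A.2) gives
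$$
\mathbb E[\hat X\Psi(\hat X)]=\int_0^1\mathbb E[\Psi'(\hat X)\Theta_s]\,ds,\qquad
\Theta_s=\big\langle\mathsf D\hat X,(\mathsf D\hat X)^{s}\big\rangle .
$$
We have $|\Theta_s|\le K$ and, in probability,
$$
\Theta_s=\alpha^4\int\Phi^2\,(\rho_\varepsilon*u^2)\big(\rho_\varepsilon*(u^s)^2\big)+o(1)=\alpha^4m_k(s)\|\Phi\|_2^2+o(1).
$$
The first equality uses the smoothness of $\Phi$. The second uses Lemma 2.4(iv) and stationarity. By (5.1),
$$
\mathbb E[\hat X\Psi(\hat X)]-\|\Phi\|_2^2\,\mathbb E\Psi'(\hat X)\to0 .
$$
Stein's characterization of the normal law [22] shows that every subsequential limit is $\mathcal N(0,\|\Phi\|_2^2)$. In particular, we may centre at a median instead of the mean. The Cramér–Wold device completes the proof. ∎

It remains to treat large coupling. Once deep wells are known to exist, the argument follows the familiar pattern of localization on islands [17].

**Theorem 5.2.** *Let $\lambda>\lambda_c$, and let $\Lambda$ be the largest eigenvalue of $\Delta+V$. There is $\theta>0$ such that $\mathbb P(\Lambda\ge3\theta\varepsilon^{-2})\to1$. Moreover, Theorem 1.1(b) holds.*

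*Proof.* The counterterm cancels in the ratio, so we take $c_\varepsilon=0$. We may assume $\|V\|_\infty\le C_0\varepsilon^{-2}$.

*Step 1: a deep well.* Since $\sqrt8\,\lambda>S$, there is $\phi\in C_c^\infty(\mathbb R^4)$ with
$$
\|\phi\|_2=1,\qquad 4\theta:=\sqrt8\,\lambda\,\|\rho*\phi^2\|_2-\|\nabla\phi\|_2^2>0 .
$$
Indeed, take a near-optimizer of (1.1) and dilate it until the effect of $\rho$ is negligible.

Put $\phi_x=\varepsilon^{-2}\phi((\cdot-x)/\varepsilon)$. On a grid of order $\varepsilon^{-4}$ points $x$, the variables $\varepsilon^2\int V\phi_x^2$ are independent centred Gaussians with variance $g\|\rho*\phi^2\|_2^2$. Their maximum converges in probability to $\sqrt8\,\lambda\|\rho*\phi^2\|_2$. The variational principle gives the first claim.

*Step 2: islands.* Let $\mathcal A=\{V\ge\theta\varepsilon^{-2}\}$ and $\ell=\varepsilon\log^2\varepsilon$. An *island* is a connected component of the open $\ell$-neighbourhood of $\mathcal A$.

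If an island has diameter greater than $20n\ell$, then some ball of radius $4n\ell$ contains $n$ points of $\mathcal A$ at mutual distances at least $\ell$. By (A.1) and finite range dependence, this has probability at most $C_n\varepsilon^{-4}(\varepsilon^{c}\log^8\varepsilon)^n$ for some $c>0$. Fix $n>4/c$ and put $r=30n\ell$.

Let $Q_j=B(x_j,r)$, where the $x_j$ form a cubic grid of mesh between $\ell/2$ and $\ell$. With probability tending to one, every island lies in some $Q_j$.

*Step 3: one island wins.* Let $\Lambda_j$ be the largest Dirichlet eigenvalue of $\Delta+V$ in $Q_j$. Call $i$ and $j$ *far* if $|x_i-x_j|>5r$. Put
$$
\Lambda_j'=\max_{i\text{ far from }j}\Lambda_i,\qquad
\mathcal B_j=\big\{\Lambda_j'=\max_i\Lambda_i\le\Lambda_j+\varepsilon^{-1}\big\}.
$$
Fix $l_0$. For $1\le l\le l_0$, let $\mathcal B_{j,l}$ be the image of $\mathcal B_j$ under the shift
$$
\xi\mapsto\xi+2l\,\varepsilon^{-1}g^{-1/2}\,1_{B(x_j,2r)} .
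$$
The shift has $L^2$-norm at most $\varepsilon^{1/2}$. The Cameron–Martin formula therefore gives $\mathbb P(\mathcal B_{j,l})\ge\frac12(\mathbb P(\mathcal B_j)-\varepsilon^5)$.

The shift raises $\Lambda_j$ by $2l/\varepsilon$ and does not change $\Lambda_j'$. On $\mathcal B_{j,l}$, we thus have $\varepsilon(\Lambda_j-\Lambda_j')\in[2l-1,2l]$. For a given $j$, these events are disjoint. Also, $\Lambda_j>\Lambda_j'$ is possible only if $j$ is not far from a maximizer, which leaves boundedly many $j$. It follows that
$$
\sum_j\mathbb P(\mathcal B_j)\le C/l_0+o(1).
$$

Let $x_\varepsilon$ be the centre of a ball that maximizes $\Lambda_j$. Since $l_0$ is arbitrary, with probability tending to one,
$$
\Lambda_j\le\Lambda-\varepsilon^{-1}\qquad\text{whenever }|x_j-x_\varepsilon|>5r. \tag{5.5}
$$

*Step 4: localization.* Let $\psi$ be a normalized real eigenfunction with eigenvalue $E\ge\Lambda-1/(2\varepsilon)$. For Lipschitz $\chi$,
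$$
\|\nabla(\chi\psi)\|_2^2+\int(E-V)\chi^2\psi^2=\int|\nabla\chi|^2\psi^2. \tag{5.6}
$$
Take $\chi=\exp(\sqrt\theta\operatorname{dist}(\cdot,\mathcal A)/\varepsilon)$. Outside $\mathcal A$, we have $E-V-\theta\varepsilon^{-2}\ge\frac12\theta\varepsilon^{-2}$. Hence (5.6) gives $\|\chi\psi\|_2\le C$. The $L^2$-mass of $\psi$ at distance at least $\ell/2$ from $\mathcal A$ is therefore smaller than every power of $\varepsilon$.

Now consider an island inside a ball $Q_j$ to which (5.5) applies. Let $\chi$ be supported on the island, equal to one on its part within distance $\ell/2$ of $\mathcal A$, and such that $|\nabla\chi|\le2/\ell$. Then (5.6) gives
$$
(E-\Lambda_j)\|\chi\psi\|_2^2\le\|\psi\nabla\chi\|_2^2 .
$$
We sum over these islands. The mass of $\psi$ outside $B(x_\varepsilon,6r)$ is thus smaller than every power of $\varepsilon$.

There are at most $C\varepsilon^{-4}$ eigenvalues above $\Lambda-1/(2\varepsilon)$. The remaining ones contribute at most $e^{t\Lambda-t/(2\varepsilon)}\|f\|_2$ to $e^{-tH_\varepsilon}f$ in $L^2$. Hence
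$$
\int_{\mathbb T\setminus B(x_\varepsilon,6r)}e^{-tH_\varepsilon}f=o(\varepsilon^4)\,e^{t\Lambda}.
$$

On the other hand, the ground state $\psi_1\ge0$ satisfies $\|\psi_1\|_4\le C/\varepsilon$ by (2.1). The inequality $1\le\|\psi_1\|_1^{1/3}\|\psi_1\|_4^{2/3}$ then gives $\|\psi_1\|_1\ge\varepsilon^2/C$. Since the semigroup preserves positivity,
$$
\int_{\mathbb T}e^{-tH_\varepsilon}f\ge(\min f)\,e^{t\Lambda}\|\psi_1\|_1^2\ge C^{-1}(\min f)\,\varepsilon^4e^{t\Lambda}.
$$
This proves the theorem. ∎

## A Gaussian estimates

We state the standard facts used above. The map $\xi\mapsto V$ is $\sqrt g$-Lipschitz into $L^2$ along Cameron–Martin directions, because $\|\rho_\varepsilon*h\|_2\le\|h\|_2$. Gaussian concentration and isoperimetry [3] therefore give the following.

**Lemma A.1.** (i) *If $X$ is $L_X$-Lipschitz on $L^2\times L^2$, then $X(V,V^t)$ satisfies $\|X-\mathbb EX\|_{L^4(\mathbb P)}\le CL_X\sqrt g$.*

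(ii) *If $\mathcal T\subset L^2$ is Borel and $\mathbb P(V\in\mathcal T)\ge\frac12$, then $\mathbb P(\operatorname{dist}_{L^2}(V,\mathcal T)\ge d)\le e^{-d^2/(2g)}$.*

On a ball of radius $\varepsilon$, the field $g^{-1/2}\varepsilon^2V$ is a rescaling of a fixed smooth Gaussian field. Concentration of its supremum gives $c_1>0$ such that, for each $\theta>0$ and small $\varepsilon$,
$$
\mathbb P\Big(\sup_{B(x,\varepsilon)}|V|\ge\theta\varepsilon^{-2}\Big)\le\varepsilon^{c_1\theta^2}. \tag{A.1}
$$

Let $\mathsf D$ be the Malliavin derivative with respect to $\xi$. Let $X=X(V,V^t)$ and $Y=Y(V)$ be Lipschitz. Then $\|\mathsf DX\|_2\le CL_X\sqrt g$, and likewise for $Y$. Gaussian integration by parts and Mehler's formula [22] give
$$
\operatorname{Cov}(X,Y)=\int_0^1\mathbb E\big\langle\mathsf DX,(\mathsf DY)^s\big\rangle\,ds. \tag{A.2}
$$
The superscript $s$ means evaluation at $s\xi+\sqrt{1-s^2}\,\xi''$, with a new independent noise $\xi''$. This noise has correlation $s$ with $\xi$, and correlation $st$ with the noise defining $V^t$.

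In Section 3, $X$ and $Y$ are smooth near $\Omega$, their $L^2$-gradients are bounded there by $L_X$ and $L_Y$, and they are composed with $\Pi$. Under $(\mathrm H_k)$, all three potentials in (A.2) lie in the interior of $\Omega$, except on an event of probability at most $3g^2$. Hence
$$
\operatorname{Cov}(X,Y)=g\int_0^1\mathbb E\big\langle\rho_\varepsilon*(\nabla_1X+t\nabla_2X),\ \rho_\varepsilon*(\nabla Y)^s\big\rangle\,ds+O(g^3L_XL_Y), \tag{A.3}
$$
where the gradients are evaluated at the projected potentials.

## B Two elementary lemmas

**Lemma B.1.** *Let $F$ be even on $\{p\in\mathbb R^4:|p|\le cq\}$, with $|\nabla^4F|\le Kq^{-4}$. Let $0<\theta\le K$, and suppose that $|F(p)-F(0)|\le K\theta$ at the points of $2\pi\mathbb Z^4$ in this ball. Then, at the same points,*
$$
|F(p)-F(0)|\le K_c\sqrt\theta\,|p|^2/q^2 .
$$

*Proof.* By enlarging $K$, we may assume $\theta\le1$. Put $h=cq\theta^{1/4}$. If $|p|\ge h$, the claim follows from the hypothesis. If $0<|p|<h$, put $n=\lfloor h/|p|\rfloor\ge h/(2|p|)$. Since $F$ is even, Taylor's formula gives
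$$
|F(p)-F(0)|\le n^{-2}|F(np)-F(0)|+Kn^2|p|^4q^{-4}\le K|p|^2(\theta h^{-2}+h^2q^{-4}).
$$
This is the claimed bound. ∎

**Lemma B.2.** *The following partitions exist. The bounds on their errors hold for every form $\mathcal E_q^W$.*

(i) *For $r\le\frac14$, a partition whose members are supported in balls of radius $r$, with error at most $Cr^{-2}\|f\|_2^2$.*

(ii) *For $r_1<r_2\le\frac14$, a partition $\chi_{\rm in},\chi_{\rm out}$ with $\chi_{\rm in}=1$ on $B(y,r_1)$ and $\chi_{\rm in}=0$ outside $B(y,r_2)$, with error at most $C(\log(r_2/r_1))^{-3/2}\|f\|_4^2$.*

*Proof.* Regard a partition as a vector-valued function $\chi$. The IMS localization identity reads
$$
\sum_i\mathcal E_q^W(\chi_if)-\mathcal E_q^W(f)=\int|\nabla\chi|^2f^2-\frac12\iint\check B_q(x-x')\,|\chi(x)-\chi(x')|^2f(x)f(x') .
$$
We have $\int|x|^2|\check B_q(x)|\,dx\le C$ and $\|\chi(\cdot+x)-\chi\|_s\le|x|\,\|\nabla\chi\|_s$. The error is therefore at most
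$$
C\min\big\{\|\nabla\chi\|_\infty^2\|f\|_2^2,\ \|\nabla\chi\|_4^2\|f\|_4^2\big\}.
$$

For (i), take a partition of mesh comparable to $r$ with $|\nabla\chi|\le C/r$. For (ii), take $\chi=(\sin\vartheta,\cos\vartheta)$, where $\vartheta$ decreases from $\pi/2$ to $0$ linearly in $\log|x-y|$ between the two radii. Then $\|\nabla\chi\|_4^4=C(\log(r_2/r_1))^{-3}$. ∎
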